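\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Vol}{Vol}
\newcommand{\Bb}{\mathbb{B}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\ip}[1]{\left\langle #1\right\rangle}

\begin{document}

\title[Gromov hyperbolicity and embeddings into the ball]{Gromov hyperbolicity, the Kobayashi metric, and holomorphic embeddings into the ball}
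\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the Kobayashi metric on a bounded convex domain is Gromov hyperbolic if and only if the domain has a holomorphic bi-Lipschitz embedding into a complex hyperbolic space of finite dimension. No boundary regularity is assumed. The same equivalence holds for bounded $\Cb$-convex domains with Lipschitz boundary, and every smoothly bounded pseudoconvex domain of finite type in $\Cb^2$ has such an embedding. These results are cases of one criterion, valid for all bounded Lipschitz domains, which is a holomorphic analogue of the Bonk--Schramm embedding theorem.
\end{abstract}

\maketitle

\section{Introduction}

This paper looks for the complex analytic reason why the Kobayashi distance $K_\Omega$ of a domain $\Omega \subset \Cb^d$ is sometimes Gromov hyperbolic. The model is the unit ball $\Bb^N \subset \Cb^N$, whose Kobayashi metric is the complex hyperbolic metric.

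Many other examples are now known. They include strongly pseudoconvex domains (Balogh and Bonk~\cite{BB2000}), convex domains of finite type (Zimmer~\cite{Z2016}), pseudoconvex domains of finite type in $\Cb^2$ (Fiacchi~\cite{F2022}), and $\Cb$-convex domains of finite type (Sarkar~\cite{S2026}). Zimmer~\cite{Z2017} found examples with singular boundary, and showed that a holomorphic disk in the boundary rules out hyperbolicity for bounded $\Cb$-convex domains of class $C^1$. Edigarian~\cite{E2026} showed that finite type does not suffice in $\Cb^3$. For general bounded convex domains, hyperbolicity has been characterized through affine rescalings~\cite{Z2022} and through an expansion property of the metric~\cite{WZ2024}.

A domain inherits hyperbolicity from the ball if it sits inside a ball without distortion.

\begin{definition}
A holomorphic map $F : \Omega \to \Bb^N$ is a \emph{bi-Lipschitz embedding} if there is $C \geq 1$ so that
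\begin{align*}
K_\Omega(z,w) \leq C K_{\Bb^N}(F(z),F(w)) \quad \text{and} \quad k_\Omega(z;v) \leq C k_{\Bb^N}(F(z); dF_z(v))
\end{align*}
for all $z,w \in \Omega$ and $v \in \Cb^d$. Here $k$ is the infinitesimal Kobayashi metric.
\end{definition}

The reverse inequalities hold, with constant one, for every holomorphic map. If $K_\Omega$ is complete, then such an $F$ identifies $\Omega$ with a closed complex submanifold of $\Bb^N$, and $(\Omega,K_\Omega)$ is Gromov hyperbolic. In metric geometry this kind of implication has a converse:

\begin{theorem}\cite{BS2000}\label{thm:BS}
A Gromov hyperbolic geodesic metric space with bounded growth at some scale has a quasi-isometric embedding into a real hyperbolic space of finite dimension.
\end{theorem}

The maps in Theorem~\ref{thm:BS} have no relation to a complex structure. We will show that there is nevertheless a holomorphic converse. Recall that a domain is \emph{$\Cb$-convex} if all of its non-empty intersections with complex lines are contractible.

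\begin{theorem}\label{thm:convex}
Suppose $\Omega \subset \Cb^d$ is a bounded convex domain or, more generally, a bounded $\Cb$-convex domain with Lipschitz boundary. Then $(\Omega, K_\Omega)$ is Gromov hyperbolic if and only if there is a holomorphic bi-Lipschitz embedding $\Omega \to \Bb^N$ for some $N$.
\end{theorem}

Convexity enters only through two standard estimates. Let $\gamma_\Omega$ be the infinitesimal Carath\'eodory metric and let $\delta_\Omega$ be the distance to the boundary. The estimates say that, for some $A \geq 1$,
\begin{align}
k_\Omega(z;v) &\leq A \gamma_\Omega(z;v) && \text{for all } z \in \Omega, \ v \in \Cb^d, \label{eq:A}\\
\abs{\log \frac{\delta_\Omega(z)}{\delta_\Omega(w)}} &\leq A K_\Omega(z,w) + A && \text{for all } z,w \in \Omega. \label{eq:B}
\end{align}
Our main result is the following.

\begin{theorem}\label{thm:main}
Suppose $\Omega \subset \Cb^d$ is a bounded domain with Lipschitz boundary. Then the following are equivalent:
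\begin{enumerate}
\item $(\Omega, K_\Omega)$ is Gromov hyperbolic and \eqref{eq:A}, \eqref{eq:B} hold for some $A \geq 1$.
\item There are $N, C \geq 1$, $\alpha > 0$, and a holomorphic bi-Lipschitz embedding $F: \Omega \to \Bb^N$ with
\begin{align*}
C^{-1} \delta_\Omega^\alpha \leq 1 - \norm{F}^2 \leq C \delta_\Omega^\alpha.
\end{align*}
\end{enumerate}
In this case $F$ can be chosen to extend to a homeomorphism of $\Ob$ onto its image which is H\"older continuous and has H\"older continuous inverse.
\end{theorem}

\begin{remark} \ \begin{enumerate}
\item The numbers $N$ and $\alpha$ depend on $\Omega$, and we do not try to optimize them.
\item The proof uses boundedness and the Lipschitz condition. It does not cover the unbounded cones of~\cite{Z2017} or their bounded projective images.
\end{enumerate}
\end{remark}

\subsection{Domains of finite type} Combining Theorem~\ref{thm:main} with known results gives:

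\begin{theorem}\label{thm:finite_type}
Suppose $\Omega \subset \Cb^d$ is a bounded pseudoconvex domain with $C^\infty$ boundary.
\begin{enumerate}
\item If $d=2$ and $\partial\Omega$ has finite type, then $\Omega$ has a holomorphic bi-Lipschitz embedding into some $\Bb^N$.
\item If $\Omega$ is $\Cb$-convex, then $\Omega$ has such an embedding if and only if $\partial \Omega$ has finite type.
\end{enumerate}
\end{theorem}

\subsection{Consequences} The embedding turns a coarse hypothesis into analytic conclusions, since functions and metrics can be pulled back from the ball.

\begin{corollary}\label{cor:consequences}
Suppose $\Omega$ satisfies the conditions in Theorem~\ref{thm:main}. Then:
\begin{enumerate}
\item the Carath\'eodory distance of $\Omega$ is bi-Lipschitz to $K_\Omega$,
\item every boundary point has a holomorphic peak function which is H\"older continuous on $\Ob$,
\item $\Omega$ has a complete K\"ahler metric whose holomorphic bisectional curvature lies between two negative constants.
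\end{enumerate}
\end{corollary}

Bracci, Gaussier, and Zimmer~\cite{BGZ} conjectured that a smoothly bounded pseudoconvex domain has a complete K\"ahler metric with this curvature property near the boundary exactly when it has finite type. Part (3) gives the existence half of that conjecture in $\Cb^2$ and for $\Cb$-convex domains.

\subsection{Earlier work} L{\o}w~\cite{L1985} and Forstneri\v{c}~\cite{F1986} proved that strongly pseudoconvex domains embed properly into balls. Noell and Stens{\o}nes~\cite{NS1990} constructed proper maps into balls from certain weakly pseudoconvex domains in $\Cb^2$. Sibony~\cite{S1986} showed that some smoothly bounded pseudoconvex domains have no proper map into any ball. These results are about properness and do not bound the distortion of the Kobayashi distance.

Our proof borrows several ideas. Pushing a map towards the sphere by adding peak functions in orthogonal directions is the method of L{\o}w and Forstneri\v{c}. Separating points scale by scale, with finitely many blocks of coordinates used in rotation, is the method of Assouad~\cite{A1983}. The comparison of inward quasi-geodesics in Lemma~\ref{lem:thin} follows~\cite{Z2017}. Estimates like Proposition~\ref{prop:contraction} were proved by other arguments for convex domains in~\cite{WZ2024} and for Lipschitz $\Cb$-convex domains in~\cite{S2026}. The use of bounded plurisubharmonic weights adapted to each scale goes back to Catlin~\cite{C1989}. Such weights were derived from Gromov hyperbolicity in~\cite{Z2022, S2026}, and our function $\lambda$ plays the role that the logarithm of the Bergman kernel has in~\cite{S2026}.

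\section{Preliminaries}

\subsection{Basic notation} Throughout, $\Omega \subset \Cb^d$ is a bounded domain whose boundary is locally a Lipschitz graph.

\begin{itemize}
\item $\Delta$ is the unit disk and $B_R(z)$ is the open Euclidean ball.
\item $\delta(z) := \dist(z, \Cb^d \setminus \Omega)$ for $z \in \Cb^d$. So $\delta = 0$ outside $\Omega$.
\item $U_t := \{ z \in \Cb^d : \dist(z,\Omega) < t\}$.
\item $k, K, \gamma$ stand for $k_\Omega, K_\Omega, \gamma_\Omega$, and $B_\Omega(z,R)$ is the open ball for $K$.
\item $X \lesssim Y$ means $X \leq CY$, and $X \asymp Y$ means $X \lesssim Y \lesssim X$. Unless we say otherwise, the positive constants $C$ and $c$ depend only on $\Omega$ and on the parameters fixed in the statement being proved.
\item A continuous function $u$ has \emph{Levi form at least} $H(z;v)$ if near each point $z$ there is a smooth $\tilde u \leq u$, with $\tilde u(z) = u(z)$, whose Levi form at $z$ is at least $H(z;\cdot)$. When $H \geq 0$ this implies that $u$ is plurisubharmonic.
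\end{itemize}

\subsection{The Kobayashi metric and distance} We normalize so that $k_\Delta(0;v) = \abs{v}$. The distance $K$ is the infimum of the $k$-lengths of curves, and
\begin{align*}
\gamma(z;v) = \sup\{ \abs{dh_z(v)} : h \in \Hol(\Omega,\Delta)\}.
\end{align*}
The supremum does not change if we require $h(z)=0$. We have $\norm{v} \lesssim \gamma(z;v) \leq k(z;v) \leq \norm{v}/\delta(z)$. If \eqref{eq:B} holds, then closed balls for $K$ are compact. So $(\Omega,K)$ is then a proper geodesic space and $\Omega$ is pseudoconvex. See~\cite{JP2013} for background.

\begin{observation}\label{obs:schwarz}
Suppose $f$ is a holomorphic map from $B_\Omega(z,R+1)$ to a domain $Y$, and $K(z,w) \leq R$. Then
\begin{align*}
k_Y(f(z); df_z(v)) \leq 2k(z;v) \quad \text{and} \quad K_Y(f(z),f(w)) \leq 2K(z,w).
\end{align*}
In particular, if $\norm{f} \leq 1$, then $\norm{df_z(v)} \leq 2k(z;v)$ and $\norm{f(z)-f(w)} \leq 2K(z,w)$. If also $f(z)=0$, then $\norm{f(w)} \leq \tanh(2R)$.
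\end{observation}

Indeed, a holomorphic disk in $\Omega$ centered in $B_\Omega(z,R+1/4)$ maps $\frac12 \Delta$ into $B_\Omega(z,R+1)$. This gives the infinitesimal estimate on all of $B_\Omega(z,R+1/4)$, and we integrate it along almost minimizing curves.

\subsection{Lipschitz domains} The following properties are standard. The third says that $\Omega$ is a uniform domain, see~\cite{GO1979}.

\begin{observation}\label{obs:lip}
There are $r_0 > 0$, $\kappa \in (0,1)$, and $\Lambda \geq 1/\kappa$ so that:
\begin{enumerate}
\item For each $x \in \partial \Omega$ there is a unit vector $e_x$ with $\delta(z+te_x) \geq \kappa t$ for all $z \in \Ob \cap B_{4r_0}(x)$ and $0 \leq t \leq r_0$.
\item Any $z,w \in \Ob$ are joined by a curve in $\Ob$ of Euclidean length at most $\Lambda \norm{z-w}$.
\item Any $z,w \in \Omega$ are joined by a curve $\sigma$ in $\Omega$ with
\begin{align}\label{eq:upper}
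K(z,w) \leq \int \frac{\norm{\sigma'}}{\delta(\sigma)} \leq \Lambda \log\left( 1 + \frac{\norm{z-w}}{\min\{\delta(z),\delta(w)\}}\right).
\end{align}
\end{enumerate}
\end{observation}

Put $s_* := \kappa r_0$. For $z \in \Cb^d$ and $0 < s \leq s_*$, choose a point $z^s$ of $\{\delta \geq s\}$ closest to $z$. Then $z^s = z$ if $\delta(z) \geq s$, and always
\begin{align*}
\delta(z^s) = \max\{\delta(z), s\}, \qquad \norm{z^s - z} \leq \dist(z,\Omega) + \Lambda s.
\end{align*}
We use these two facts without further comment.

\subsection{Gromov hyperbolic metric spaces} A proper geodesic space is \emph{Gromov hyperbolic} if its geodesic triangles are uniformly thin. Geodesic quadrilaterals are then uniformly thin too. In such a space a quasi-geodesic segment is at bounded Hausdorff distance from any geodesic with the same endpoints, and the bound depends only on the constants involved. A geodesic space which embeds quasi-isometrically into a Gromov hyperbolic space has uniformly thin triangles. See~\cite[Chapter III.H, Theorems 1.7 and 1.9]{BH1999}.

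\subsection{The $\bar\partial$-equation} We use H\"ormander's estimate in the following form.

\begin{theorem}\cite[Appendix]{B2005}\label{thm:hormander}
Suppose $D \subset \Cb^d$ is pseudoconvex, $\Psi$ is plurisubharmonic on $D$, and $\omega$ is a $\bar\partial$-closed $(0,1)$-form with $L^2_{\rm loc}$ coefficients. If $i \bar\omega \wedge \omega \leq H\, i\partial\bar\partial \Psi$ for a locally bounded function $H \geq 0$, then $\bar\partial u = \omega$ has a solution with $\int_D \abs{u}^2 e^{-\Psi} \leq \int_D He^{-\Psi}$.
\end{theorem}

\section{A contraction estimate for translations}\label{sec:contraction}

In Sections~\ref{sec:contraction}, \ref{sec:charts}, and~\ref{sec:peak} we assume that $\Omega$ satisfies condition (1) of Theorem~\ref{thm:main}. In this section we show that translating away from the boundary contracts the Kobayashi metric at a definite rate. This is the only place where Gromov hyperbolicity is used.

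For $z \in \Omega$ and $u \in \Cb^d$ let
\begin{align*}
n(z;u) := \min\{1, K(z,z+u)\},
\end{align*}
with $n(z;u) := 1$ when $z+u \notin \Omega$.

\begin{lemma}\label{lem:translation}
Fix $R \geq 1$. If $z,y \in \Omega$ and $\norm{y-z} \leq R \min\{\delta(z),\delta(y)\}$, then $k(y;\cdot) \asymp k(z;\cdot)$ and $n(y;\cdot) \asymp n(z;\cdot)$.
\end{lemma}

\begin{proof}
By \eqref{eq:B}, $\delta \geq e^{-3A}\delta(z)$ on $B_\Omega(z,2)$. So if $\norm{y-z} < e^{-3A}\delta(z)$, translation by $y-z$ maps $B_\Omega(z,2)$ into $\Omega$. Observation~\ref{obs:schwarz} then gives $k(y;\cdot) \leq 2k(z;\cdot)$ and $n(y;\cdot) \leq 2n(z;\cdot)$. In general, the curve in \eqref{eq:upper} lets us pass from $z$ to $y$, and from $y$ to $z$, in a bounded number of such steps.
\end{proof}

\begin{lemma}\label{lem:thin}
There is $C_0>0$ with the following property. For every $R>0$ there is $E \geq 1$ so that $K(z^s,w^s) \leq C_0$ whenever $K(z,w) \leq R$ and $E\delta(z) \leq s \leq s_*$.
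\end{lemma}

\begin{proof}
If $E$ is large, then $\delta(w) \leq s$ by \eqref{eq:B}. By \eqref{eq:B} and \eqref{eq:upper}, the paths $t \mapsto z^t$ for $\delta(z) \leq t \leq s_*$ and $t \mapsto w^t$ for $\delta(w) \leq t \leq s_*$ are quasi-geodesics in the parameter $\log t$, with uniform constants. They start at $z$ and $w$ and end in the compact set $\{\delta \geq s_*\}$. Since quadrilaterals are thin, there is $C$, independent of $R$, so that $z^s$ is within $C$ of a geodesic from $z$ to $w$ or within $C$ of some $w^t$.

In the first case $K(z,z^s) \leq R+C$, which contradicts \eqref{eq:B} if $\log E > A(R+C+1)$. In the second case $\abs{\log (t/s)} \leq A(C+1)$ by \eqref{eq:B}. Then \eqref{eq:upper} bounds $K(w^t,w^s)$ independently of $R$.
\end{proof}

By Observation~\ref{obs:lip} there is $C_1$ with $K(w+se_x, w^s) \leq C_1$ for all $x \in \partial\Omega$, $w \in \Omega \cap B_{4r_0}(x)$, and $s \leq s_*$. Let
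\begin{align*}
R_0 := C_0+2C_1, \qquad \theta_0 := \tanh(2R_0) < 1,
\end{align*}
and let $E$ be the constant of Lemma~\ref{lem:thin} for $R = R_0+1$.

\begin{lemma}\label{lem:small}
The function $m(z) := \sup\{ \norm{w-z} : w \in B_\Omega(z,R_0+1)\}$ tends to zero as $\delta(z) \to 0$.
\end{lemma}

\begin{proof}
Suppose $s := E\delta(z) \leq s_*$ and $w \in B_\Omega(z,R_0+1)$. Then $K(z^s,w^s) \leq R_0$. Applying Observation~\ref{obs:schwarz} to $y \mapsto y-z^s$ gives $\norm{w^s-z^s} \leq \theta_0 m(z^s)$. Hence $m(z) \leq \theta_0 m(z^s) + 2\Lambda s$. So the finite number $\limsup_{\delta(z) \to 0} m(z)$ is at most $\theta_0$ times itself.
\end{proof}

\begin{proposition}\label{prop:contraction}
There is $\epsilon \in (0,1]$ with the following property. Fix $R \geq 1$. If $z,y \in \Omega$ and $\norm{y-z} \leq R\delta(y)$, then
\begin{align*}
k(y;v) &\lesssim \big(\delta(z)/\delta(y)\big)^\epsilon\, k(z;v) \quad \text{for all } v, \\
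n(y;u) &\lesssim \big(\delta(z)/\delta(y)\big)^\epsilon\, n(z;u) \quad \text{whenever } n(z;u)<1.
\end{align*}
\end{proposition}

\begin{proof}
Choose $\epsilon \in (0,1]$ with $\theta_0 \leq (4E)^{-\epsilon}$, and choose $s' \leq s_*$ so that $m < r_0$ on $\{0<\delta \leq 2s'\}$. Let $x \in \partial\Omega$ be closest to $z$. Put $t_0 = 0$, $t_j = (4E)^j\delta(z)$ for $j \geq 1$, and $z_j = z+t_je_x$. Let $J$ be the largest index with $t_J \leq \min\{\delta(y), s'\}$. Since $\delta(z) \leq (1+R)\delta(y)$, we have
\begin{align}\label{eq:top}
\delta(z_J) \asymp (4E)^J\delta(z) \asymp \delta(y) \quad \text{and} \quad \norm{z_J-y} \lesssim \delta(y).
\end{align}

Let $j<J$ and $s = t_{j+1}-t_j$. Then $E\delta(z_j) \leq s \leq s_*$ and $B_\Omega(z_j,R_0+1) \subset B_{4r_0}(x)$. By Lemma~\ref{lem:thin} and the choice of $C_1$,
\begin{align*}
K(w+se_x, z_{j+1}) \leq R_0 \quad \text{for all } w \in B_\Omega(z_j,R_0+1).
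\end{align*}
Now let $h \in \Hol(\Omega,\Delta)$ vanish at $z_J$. By descending induction and Observation~\ref{obs:schwarz}, the function $w \mapsto h(w+z_J-z_j)$ is defined on $B_\Omega(z_j,R_0+1)$ and is bounded there by $\theta_0^{J-j}$. The case $j=0$ gives $\gamma(z_J;v) \leq 2\theta_0^J k(z;v)$. Together with \eqref{eq:A}, \eqref{eq:top}, and Lemma~\ref{lem:translation}, this proves the first estimate.

For the second, let $\sigma$ be a curve from $z$ to $z+u$ of $k$-length $\ell<1$, and let $\hat\sigma = \sigma+y-z$. Until $\hat\sigma$ first leaves $B_\Omega(y,1)$ we have $\delta(\hat\sigma) \asymp \delta(y)$ and $\delta(\sigma) \asymp \delta(z)$. By the first estimate, this initial part of $\hat\sigma$ has length $\lesssim (\delta(z)/\delta(y))^\epsilon \ell$. It is either all of $\hat\sigma$ or has length at least one. In both cases its length is at least $n(y;u)$.
\end{proof}

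Taking $y$ to be a fixed point of $\Omega$ shows that
\begin{align}\label{eq:euclid}
\norm{v} \lesssim \delta(z)^\epsilon k(z;v), \qquad \text{and} \qquad \norm{u} \lesssim \delta(z)^\epsilon \ \text{ if } n(z;u) < 1.
\end{align}

\section{Local charts and a potential}\label{sec:charts}

We first show that \eqref{eq:A} provides charts of uniform size.

\begin{lemma}\label{lem:charts}
There are $r, r_1 \in (0,1)$ so that for every $q \in \Omega$ there are a map $\zeta_q \in \Hol(\Omega,\Delta^d)$ with $\zeta_q(q)=0$ and an open set $Q_q$ with the following properties:
\begin{enumerate}
\item $B_\Omega(q,r_1) \subset Q_q \subset B_\Omega(q,1) \cap B_{r_0}(q)$,
\item $\zeta_q$ maps $Q_q$ biholomorphically onto $B_r(0)$,
\item $k(z;v) \asymp \norm{d(\zeta_q)_z(v)}$ and $K(z,w) \asymp \norm{\zeta_q(z)-\zeta_q(w)}$ for $z,w \in Q_q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\zeta = \zeta_q$ maximize $\abs{\det d\zeta_q}$, the Jacobian at $q$, among maps in $\Hol(\Omega,\Delta^d)$ vanishing at $q$. Suppose $h \in \Hol(\Omega,\Delta)$ vanishes at $q$, and write $dh_q$ as a linear combination of the differentials of the components of $\zeta$. Replacing one component by $h$ shows that each coefficient has modulus at most one.

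Let $\Phi$ be the local inverse of $\zeta$ with $\Phi(0)=q$. Let $B_a(0)$ be the largest ball to which $\Phi$ extends as a holomorphic map into $\Omega$. On this ball define
\begin{align*}
\mu(\xi) := \max_{\norm{v}=1} \gamma(\Phi(\xi); d\Phi_\xi(v)) = \sup_{h \in \Hol(\Omega,\Delta)} \norm{d(h \circ \Phi)_\xi}.
\end{align*}
Then $\mu$ is continuous, $\mu \geq 1$, and $\mu(0) \leq \sqrt d$.

Fix $\xi$ and a unit vector $v$. By \eqref{eq:A} there is $\varphi \in \Hol(\Delta,\Omega)$ with $\varphi(0) = \Phi(\xi)$ and $\varphi'(0) = d\Phi_\xi(v)/(2A\mu(\xi))$. Near $0$ we have $h \circ \varphi = (h\circ\Phi) \circ (\zeta \circ \varphi)$. Differentiate twice, and apply the Cauchy estimates to $h \circ \varphi$ and $\zeta \circ \varphi$. This gives
\begin{align*}
\abs{d^2(h \circ \Phi)_\xi(v,v)} \leq 4A^2\mu(\xi)^2\big(2+2\sqrt d\, \mu(\xi)\big) \lesssim \mu(\xi)^3.
\end{align*}
Polarizing and integrating along rays, we obtain $\mu(\xi) \leq \sqrt d + C\norm{\xi}\int_0^1 \mu(t\xi)^3dt$. So there is $r>0$, independent of $q$, with $\mu \leq 2\sqrt d$ on $B_{\min\{a,r\}}(0)$. By \eqref{eq:A}, $\Phi$ is uniformly Lipschitz from this ball to $(\Omega,K)$.

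Suppose $a<r$. Since $K$ is complete, $\Phi$ extends continuously to the closed ball. On the image we have $\gamma(\cdot\,;v) \leq 2\sqrt d \norm{d\zeta(v)}$, so $\zeta$ is locally invertible there. The local inverses extend $\Phi$ to a larger ball, which is a contradiction. So $a \geq r$ and we put $Q_q = \Phi(B_r(0))$.

Now (2) holds, and (3) follows because $\norm{d\zeta(v)} \leq \sqrt d\, k(\cdot\,;v)$ on $\Omega$. The second inclusion in (1) holds after decreasing $r$. The first holds with $r_1 = r/\sqrt d$, because $Q_q$ is a component of $\zeta^{-1}(B_r(0))$.
\end{proof}

By the lemma, each $K$-ball of radius $r_1$ is covered by a bounded number of $K$-balls of radius $r_1/10$. As $K$ is a length metric, induction gives:

\begin{observation}\label{obs:count}
There is $b>0$ so that a subset of $\Omega$ which is $\frac12$-separated for $K$ has $\lesssim e^{bR}$ points in any $K$-ball of radius $R$.
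\end{observation}

Next define
\begin{align*}
\lambda(z) := \max\left\{ \log\abs{\det df_z} + \norm{f(z)}^2 : f \in \Hol(\Omega,\Delta^d)\right\}.
\end{align*}
By Montel's theorem the maximum is attained and $\lambda$ is continuous.

\begin{lemma}\label{lem:potential} \
\begin{enumerate}
\item $\abs{\lambda(z) - \log\abs{\det d(\zeta_q)_z}} \lesssim 1$ for $z \in Q_q$.
\item $\lambda$ has Levi form at least $c\,k^2$.
\item Fix $R \geq 1$. If $\norm{y-z} \leq R\delta(y)$, then $\lambda(z) \geq \lambda(y) + \epsilon \log(\delta(y)/\delta(z)) - C$.
\item $\abs{\lambda(z)-\lambda(w)} \lesssim K(z,w)$ for all $z,w \in \Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $f \in \Hol(\Omega,\Delta^d)$, the map $\tilde f = f \circ (\zeta_q|_{Q_q})^{-1}$ has uniformly bounded derivative by Lemma~\ref{lem:charts}. Also $\zeta_q$ competes in the definition of $\lambda$. This proves (1).

Now take $q=z$ and let $f$ attain the maximum at $z$. Then $|\det d\tilde f_0| \gtrsim 1$, so $d\tilde f_0$ has uniformly bounded inverse. Hence $\norm{df_z(v)} \gtrsim k(z;v)$. The function $\log\abs{\det df}+\norm{f}^2$ touches $\lambda$ from below at $z$, and this proves (2). The Cauchy estimates for $\tilde f$ also show that
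\begin{align}\label{eq:lambda_lower}
\lambda(z+u) \geq \lambda(z) - Cn(z;u) - \abs{h_z(u)-h_z(0)}
\end{align}
when $n(z;u)$ is less than a uniform constant. Here $h_z(u) := \log\abs{\det d(\zeta_z)_{z+u}}$, which is pluriharmonic on $Q_z-z$.

In the situation of (3), Proposition~\ref{prop:contraction} gives
\begin{align*}
\norm{d(\zeta_y)_y(v)} \lesssim (\delta(z)/\delta(y))^\epsilon \norm{d(\zeta_z)_z(v)}.
\end{align*}
Taking determinants and using $\delta(z) \lesssim \delta(y)$ proves (3).

By \eqref{eq:lambda_lower}, symmetry, and the length property, (4) follows once we show that $\abs{h_z(u)-h_z(0)} \lesssim n(z;u)$ when $n(z;u)$ is less than a uniform constant. Let $z_0=z$, and let $z_j = z^{2^j\delta(z)}$ for $1 \leq j \leq J$, where $J \geq 0$ is the least integer with $2^{J+1}\delta(z) > s_*$. By Lemma~\ref{lem:translation} there is a uniform $c>0$ so that $h_{z_j}$ and $h_{z_{j+1}}$ are both defined on $\{u : n(z_j;u)<c\}$. Their difference $g_j$ is uniformly bounded there. This follows from (1) and from (3), applied in both directions to the points $z_j+u$ and $z_{j+1}+u$. The function $g_J := h_{z_J}$ is uniformly bounded too, since $z_J$ lies in a fixed compact set. The gradient estimate for bounded pluriharmonic functions in the chart at $z_j$, followed by Proposition~\ref{prop:contraction}, gives
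\begin{align*}
\abs{g_j(u)-g_j(0)} \lesssim n(z_j;u) \lesssim 2^{-\epsilon j} n(z;u)
\end{align*}
when $n(z;u)$ is small. Since $h_z = g_0+\dots+g_J$, this proves (4).
\end{proof}

\section{Peak maps}\label{sec:peak}

In this section we construct holomorphic maps near $\Ob$ which give coordinates at one place and one scale, and which decay rapidly elsewhere. We move the charts of Lemma~\ref{lem:charts} to the boundary by translation. For $p, z \in \Cb^d$ and $s \leq s_*$ put
\begin{align*}
Q_s(p) := Q_{p^s}+p-p^s, \qquad \zeta_{p,s}(z) := \zeta_{p^s}(z+p^s-p), \qquad n_s(p,z) := n(p^s;z-p).
\end{align*}
Then $\zeta_{p,s}$ maps $Q_s(p)$ biholomorphically onto $B_r(0)$ and sends $p$ to $0$. On $Q_s(p)$ we have $\norm{\zeta_{p,s}} \asymp n_s(p,\cdot)<1$.

\subsection{Plurisubharmonic bumps}

\begin{lemma}\label{lem:bump}
There is $\tau \in (0,1)$ with the following property. If $s \leq s_*$, $p \in \Ob$, and $\delta(p) \leq \tau s$, then there is a continuous plurisubharmonic function $\phi$ on $U_{\kappa\tau s/2}$ so that:
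\begin{enumerate}
\item $0 \leq \phi \lesssim 1$, $\phi(p) \geq 1$, and $\phi=0$ outside $Q_s(p)$,
\item $\abs{\phi(z)-\phi(p)} \lesssim n_s(p,z)$,
\item $\phi - \norm{\zeta_{p,s}}^2$ is plurisubharmonic on $\{\phi>0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $q=p^s$, $\zeta = \zeta_{p,s}$, and $\ell = \log(1/\tau) \geq 1$. Let $x \in \partial\Omega$ be closest to $p$. Until $\tau$ is fixed, all constants are independent of $\tau$.

For $z \in Q_s(p) \cap U_{\kappa\tau s/2}$ consider the two points $y = z+\tau s e_x$ and $y' = z+q-p$. By Observation~\ref{obs:lip}, $\delta(y) \geq \kappa\tau s/2$. Also $y' \in Q_q$, $\delta(y') \asymp s$, and $\norm{y-y'} \lesssim s$. So $X := \log(s/\delta(y))$ satisfies $-C \leq X \leq \ell+C$. By Lemma~\ref{lem:potential} and \eqref{eq:upper},
\begin{align}\label{eq:X}
\epsilon X - C \leq \lambda(y)-\lambda(q) \leq C(1+\abs{X}) \leq C_2\ell.
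\end{align}
Define
\begin{align*}
h(z) := \lambda(z+\tau s e_x) - \lambda(q) - \frac{\epsilon\ell}{2} - \frac{4C_2\ell}{r^2}\norm{\zeta(z)}^2.
\end{align*}
Then $h<0$ where $\norm{\zeta} \geq r/2$. At $z=p$ we have $\delta(y) \leq 2\tau s$, so $h(p) \geq \epsilon\ell/2-C$.

Where $h>-1$, the estimate \eqref{eq:X} forces $X \geq c\ell-C$. At such points Proposition~\ref{prop:contraction} gives
\begin{align*}
k(y;v) \gtrsim e^{\epsilon X}k(y';v) \gtrsim e^{c\epsilon\ell}\norm{d\zeta_z(v)}.
\end{align*}
So on $\{h>-1\}$ the function $h$ has Levi form at least $(c'e^{2c\epsilon\ell}-C\ell)\norm{d\zeta}^2$. Fix $\tau$ so small that this coefficient and $h(p)$ are both at least one. Let $\phi = \max\{h,0\}$, extended by zero outside $Q_s(p)$. Then $\phi$ is plurisubharmonic and satisfies (1) and (3).

Since $\phi$ is bounded, it suffices to check (2) when $n_s(p,z)$ is small. Then $z \in Q_s(p)$, and $K(p+\tau se_x, z+\tau se_x) \lesssim n_s(p,z)$ by Lemma~\ref{lem:translation}. So (2) follows from Lemma~\ref{lem:potential}(4).
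\end{proof}

\subsection{Holomorphic maps with rapid decay} We now sum the bumps over all larger scales and use the result as a weight.

\begin{lemma}\label{lem:L2}
Fix $R,M \geq 1$ and let $t>0$ be sufficiently small. Suppose $p \in \Ob$, $\delta(p) \leq t$, and $D$ is a pseudoconvex open set with $Q_t(p) \subset D \subset U_{Rt}$. Then there is a holomorphic map $f: D \to \Cb^{d+1}$ which has the same value and derivative at $p$ as $(1,\zeta_{p,t})$, and which satisfies
\begin{align*}
\norm{f(z)} \lesssim e^{-MK(z^t,p^t)} \quad \text{whenever } Q_t(z) \subset D.
\end{align*}
\end{lemma}

\begin{proof}
Consider the scales $s_j = 2^{j+1}Rt/(\kappa\tau)$ with $j \geq 0$ and $s_j \leq s_*$. Let $\phi_j$ be the function of Lemma~\ref{lem:bump} for $p$ and $s_j$. Then $W := \sum_j (\phi_j-\phi_j(p))$ is plurisubharmonic on $U_{Rt}$. We claim that
\begin{align}\label{eq:W}
W(z) \leq C - cK(z^t,p^t).
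\end{align}

Let $J$ be the first index with $n_{s_J}(p,z)<1$, or the number of scales if there is no such index. Each term with $j<J$ is at most $-1$. By Proposition~\ref{prop:contraction}, a term with $j \geq J$ has modulus $\lesssim 2^{-\epsilon(j-J)}$. So $W(z) \leq C-J$. If the index exists, then $y = z+p^{s_J}-p$ lies in $B_\Omega(p^{s_J},1)$. Applying \eqref{eq:upper} to the pairs $z^t,y$ and $p^{s_J},p^t$ gives $K(z^t,p^t) \lesssim 1+J$. If it does not exist, then $2^Jt \asymp 1$ and \eqref{eq:upper} gives the same bound directly. This proves \eqref{eq:W}.

Write $\zeta = \zeta_{p,t}$. By Lemmas~\ref{lem:translation} and~\ref{lem:bump} there is a uniform $r' \in (0,r)$ so that on $Q' := \{z \in Q_t(p) : \norm{\zeta(z)}<r'\}$ we have $\phi_0>0$ and $\norm{d\zeta_{p,s_0}(v)} \asymp \norm{d\zeta(v)}$. On $Q'$ we then have $J=0$, so $\abs{W} \lesssim 1$. Also $W-c\norm{\zeta}^2$ is plurisubharmonic there.

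Let $\chi = \chi_0 \circ \zeta$, extended by zero outside $Q'$. Here $0 \leq \chi_0 \leq 1$ is a fixed smooth function with compact support in $B_{r'}(0)$ which equals one on $B_{r'/2}(0)$. For large $M'$ the weight
\begin{align*}
\Psi := M'W + (2d+2)\chi\log\norm{\zeta}
\end{align*}
is plurisubharmonic on $D$, and $\Psi-\norm{\zeta}^2$ is plurisubharmonic on $Q'$. Apply Theorem~\ref{thm:hormander} to each component of $(1,\zeta)\bar\partial\chi$, with $H$ a constant multiple of the indicator function of the support of $\bar\partial\chi$. We obtain $u$ so that $f := \chi\cdot(1,\zeta)-u$ is holomorphic and $\int_D \norm{u}^2e^{-\Psi} \lesssim \Vol(Q_t(p))$. Near $p$ the map $u$ is holomorphic, and the pole of $\Psi$ forces $u(p)=0$ and $du_p=0$. Since $\Psi \leq M'W$, parts (1) and (4) of Lemma~\ref{lem:potential} give
\begin{align*}
\int_D \norm{f}^2e^{-M'W} \lesssim \Vol(Q_t(p)) \asymp e^{-2\lambda(p^t)}.
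\end{align*}

Suppose $Q_t(z) \subset D$. If $w \in Q_t(z)$, then $w+z^t-z \in B_\Omega(z^t,1)$, so $K(w^t,z^t) \lesssim 1$ by \eqref{eq:upper}. The mean value inequality in the chart $\zeta_{z,t}$ and \eqref{eq:W} now give
\begin{align*}
\norm{f(z)}^2 \lesssim e^{2\lambda(z^t)}\int_{Q_t(z)}\norm{f}^2 \lesssim \exp\Big(2\lambda(z^t)-2\lambda(p^t)-cM'K(z^t,p^t)\Big).
\end{align*}
Here $c$ does not depend on $M'$. Since $\lambda$ is Lipschitz for $K$, a large $M'$ gives the required decay.
\end{proof}

\subsection{Pseudoconvex neighborhoods} To apply Lemma~\ref{lem:L2} globally we need neighborhoods of $\Ob$ of the right size. We obtain them by first applying the lemma locally.

\begin{lemma}\label{lem:stein}
There is $R \geq 1$ so that for all small $t>0$ there is a pseudoconvex open set $D$ with $U_t \subset D \subset U_{Rt}$.
\end{lemma}

\begin{proof}
Fix $x \in \partial\Omega$ and let $X = \Ob \cap \overline{B_{r_0}(x)}$. For small $t$ the set
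\begin{align*}
\{ z \in B_{3r_0}(x) : z+(2\Lambda t/\kappa)e_x \in \Omega\}
\end{align*}
is pseudoconvex, lies in $U_{3\Lambda t/\kappa}$, and contains $U_{2\Lambda t} \cap B_{3r_0}(x)$. So it contains $Q_t(z)$ for every $z \in X$. Let $g_t$ be the first component of the map in Lemma~\ref{lem:L2} for this set, with $p=x$ and $M=1$. Then $g_t$ is holomorphic near $X$, $g_t(x)=1$, and $\abs{g_t} \lesssim 1$ on $X$. By \eqref{eq:B} and \eqref{eq:euclid}, a $K$-ball of fixed radius about $x^t$ shrinks to $x$ as $t \to 0$. So $g_t \to 0$ uniformly on compact subsets of $X \setminus \{x\}$.

Let $\eta = \kappa/10$ and $\eta' = \kappa\eta/4$. We average these functions, as in Bishop's construction of peak functions. Choose successively neighborhoods $B_{r_0/2}(x) = O_0 \supset O_1 \supset \cdots$ of $x$ and numbers $t_1,t_2,\dots$ so that $\abs{g_{t_i}}<\eta'/2$ on $X \setminus O_{i-1}$ and $\abs{g_{t_i}-1}<\eta'/2$ on $O_i$. At each point of $X$, all but at most one of the $g_{t_i}$ are within $\eta'/2$ of $\{0,1\}$. So for large $I$ the function $h_x := 1+\eta-\frac1I\sum_{i=1}^I g_{t_i}$ satisfies
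\begin{itemize}
\item $h_x(x) = \eta$,
\item $\dist(h_x,[\eta,1+\eta])<\eta'$ on a neighborhood of $X$,
\item $\abs{h_x-1-\eta}<\eta'$ on a neighborhood of $X \cap \partial B_{r_0}(x)$.
\end{itemize}

Each $x$ has a neighborhood in $B_{r_0}(x)$ on which $\abs{h_x}<2\eta$. Choose a finite set $Z \subset \partial\Omega$ whose neighborhoods cover $\partial\Omega$. For small $s>0$ define
\begin{align*}
D := \left\{ z \in U_{3\eta s} : z+sh_x(z)e_x \in \Omega \text{ for all } x \in Z \text{ with } \norm{z-x} \leq r_0\right\}.
\end{align*}
By Observation~\ref{obs:lip}, the condition for $x$ holds as soon as
\begin{align*}
\dist(z,\Omega)+s\abs{h_x(z)-a}<\kappa sa \quad \text{for some } a \in [\eta,1+\eta].
\end{align*}
So $U_{\kappa\eta s/2} \subset D$. Taking $a = 1+\eta$ shows that the condition for $x$ is automatic at points of $U_{3\eta s}$ near $\partial B_{r_0}(x)$. Hence, near each point of $U_{3\eta s}$, the set $D$ is a finite intersection of preimages of $\Omega$ under holomorphic maps.

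A point of $D \setminus \Omega$ lies in one of the chosen neighborhoods, and therefore in $U_{2\eta s}$. So $\overline{D} \subset U_{3\eta s}$. Thus $D$ is open and locally pseudoconvex at every boundary point, hence pseudoconvex. Take $s = 2t/(\kappa\eta)$.
\end{proof}

\begin{proposition}\label{prop:peak}
Fix $M \geq 1$. There is $t_0 \in (0,s_*]$ so that for each $p \in \Omega$ with $t := \delta(p) \leq t_0$ there is a map $f_p$ into $\Cb^{d+1}$, holomorphic near $\Ob$, with the following properties. Let $z,w \in \Ob$ with $n_t(z,w)<1$, and let $v \in \Cb^d$.
\begin{enumerate}
\item With $\omega = e^{-MK(z^t,p)}$ we have
\begin{align*}
\norm{f_p(z)} \lesssim \omega, \quad \norm{d(f_p)_z(v)} \lesssim \omega\, k(z^t;v), \quad \norm{f_p(z)-f_p(w)} \lesssim \omega\, n_t(z,w).
\end{align*}
\item If $K(z^t,p) \leq 1/2$, then $\norm{f_p(z)} \geq 1/2$ and $\norm{f_p(z)-f_p(w)} \gtrsim n_t(z,w)$.
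\end{enumerate}
\end{proposition}

\begin{proof}
Let $T = Ht$, where $H \geq 1$ will be a large constant. By Lemma~\ref{lem:stein} we can apply Lemma~\ref{lem:L2} at scale $T$ on a set $D \supset U_{3\Lambda T}$. Let $f_p$ be the resulting map. Then
\begin{align}\label{eq:decay}
\norm{f_p(y)} \leq Ce^{-MK(y^T,p^T)} \quad \text{for } y \in U_{2\Lambda T},
\end{align}
where $C$ does not depend on $H$.

Write $q = p^T$ and $\zeta = \zeta_{p,T}$. Since $Q_T(p) \subset U_{2\Lambda T}$, the map $\xi \mapsto f_p(\zeta^{-1}(\xi))-(1,\xi)$ is uniformly bounded on $B_r(0)$. It vanishes to second order at $0$. So it has norm at most $1/2$ and is $\frac12$-Lipschitz on a ball $B_{r''}(0)$, where $r''$ does not depend on $H$.

Suppose $K(z^t,p) \leq 1/2$, and put $z' = z+q-p$ and $w' = w+q-p$. Proposition~\ref{prop:contraction} gives $n(q;z^t-p) \leq CH^{-\epsilon}$, and we have $\norm{z-z^t} \leq \Lambda T/H$. So for large $H$ we have $z' \in \Omega$ and $K(q,z') \leq CH^{-\epsilon}$. Applying Proposition~\ref{prop:contraction} to $z^t$ and $z'$ then gives $n(z';w-z) \leq CH^{-\epsilon}$. We can therefore fix $H$ so that $z$ and $w$ always lie in $\zeta^{-1}(B_{r''}(0))$. Then $\norm{f_p(z)} \geq 1/2$ and, by Lemma~\ref{lem:translation},
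\begin{align*}
2\norm{f_p(z)-f_p(w)} \geq \norm{\zeta(z)-\zeta(w)} \asymp K(z',w') = n(z';w-z) \asymp n_t(z,w).
\end{align*}
This proves (2).

For any $z \in \Ob$, the map $y \mapsto f_p(y+z-z^t)$ is holomorphic on $\Omega$. If $y \in B_\Omega(z^t,2)$, then \eqref{eq:upper} bounds $K((y+z-z^t)^T,z^t)$, and it also bounds $K(p^T,p)$. So by \eqref{eq:decay} this map has norm $\lesssim \omega$ on $B_\Omega(z^t,2)$. Now (1) follows from Observation~\ref{obs:schwarz}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

First suppose that (2) holds. The function $\log(1-\norm{\cdot}^2)$ is $2$-Lipschitz for $K_{\Bb^N}$, so \eqref{eq:B} holds and $(\Omega,K)$ is proper and geodesic. It embeds quasi-isometrically into $\Bb^N$, so it is Gromov hyperbolic. Finally $k_{\Bb^N} = \gamma_{\Bb^N}$ and $F$ does not increase the Carath\'eodory metric, so \eqref{eq:A} holds.

For the rest of the section suppose that (1) holds. \medskip

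\textbf{Idea of Proof:} \emph{We build $F$ as a series $\sum G_j$, where $G_j$ is a sum of peak maps at a scale $t_j$. Each peak map is added in directions orthogonal to the current value of the map, and the amplitudes keep $1-\norm{G_0+\dots+G_j}^2$ comparable to $\theta^j$ on $\partial\Omega$. The scales are far apart, so by Proposition~\ref{prop:contraction} the earlier terms are almost constant at scale $t_j$. Two points which first come apart at scale $t_j$ are separated by $G_j$. The next few terms lie in other coordinates and cannot undo this. The formula for the distance in the ball then gives the bi-Lipschitz estimate.}

\subsection{Comparing scales} If $u$ is a $C^1$ map near $\Ob$ with values in a Euclidean space, let $[u]_T$ be the least constant so that
\begin{align*}
\norm{du_z(v)} \leq [u]_T\, k(z^T;v) \quad \text{for all } z \in \Ob, \ v \in \Cb^d.
\end{align*}
Since $k(z^T;v) \leq \norm{v}/T$, Observation~\ref{obs:lip} gives
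\begin{align}\label{eq:lip}
\norm{u(z)-u(w)} \leq \Lambda [u]_T \norm{z-w}/T \quad \text{for } z,w \in \Ob.
\end{align}

\begin{lemma}\label{lem:scales}
Suppose $0<t = \delta(p) \leq T \leq s_*$ and $z \in \Ob$. Let
\begin{align*}
\Theta = [u]_T\,(t/T)^\epsilon e^{2AK(z^t,p)}.
\end{align*}
Then $\norm{u(z)-u(p)} \lesssim \Theta$ and $\norm{du_z(v)} \lesssim \Theta\, k(z^t;v)$.
\end{lemma}

\begin{proof}
Write $\ell = K(z^t,p)$ and join $p$ to $z^t$ by a curve of $k$-length at most $\ell+1$. By \eqref{eq:B}, every point $y$ of the curve has $\delta(y) \lesssim te^{A\ell}$. So Proposition~\ref{prop:contraction} gives
\begin{align*}
k(y^T;v) \lesssim (t/T)^\epsilon e^{A\ell}k(y;v) \quad \text{and} \quad k(z^T;v) \lesssim (t/T)^\epsilon e^{A\ell}k(z^t;v).
\end{align*}
The second inequality bounds $du_z$. Integrating the first along the curve bounds $u(z^t)-u(p)$, and \eqref{eq:lip} bounds $u(z)-u(z^t)$.
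\end{proof}

\subsection{The construction} Apply Proposition~\ref{prop:peak} with $M = b+2A+2$. By Observation~\ref{obs:count}, every $\frac12$-separated set $P \subset \Omega$ and every $y \in \Omega$ satisfy
\begin{align}\label{eq:sum}
\sum_{p \in P} e^{-MK(y,p)}e^{2AK(y,p)} \lesssim e^{-K(y,P)}.
\end{align}
In particular there is $S \geq 1$ with $\sum_{p \in P}\norm{f_p}^2 \leq S$ on $\Ob$ whenever $t \leq t_0$ and $P \subset \{\delta = t\}$ is $\frac12$-separated. Fix
\begin{align*}
\beta = \frac{1}{10S}, \qquad \theta = 1-\frac{\beta}{8}, \qquad \beta' = \frac{1-\theta}{4S}.
\end{align*}

The construction has three further parameters $R$, $L$, and $m$. They will be taken large, in this order. Until Subsection~\ref{subsec:end}, implicit constants do not depend on them or on the index $j$. We assume from the start that $R \geq 1$ and $L^{-\epsilon} \leq \theta/2$.

Let $t_j = t_0L^{-j}$. For $j \geq 1$ let $P_j$ be a maximal $\frac12$-separated subset of $\{\delta = t_j\}$. It is finite. Let $\nu = \nu(R)$ bound the number of points of any $P_j$ in a closed $K$-ball of radius $2R$. Our target is the orthogonal sum
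\begin{align*}
\Cb^N = \Cb^d \oplus E_1 \oplus \dots \oplus E_m, \qquad \dim E_i = 1+(d+1)\nu.
\end{align*}
The indices of the $E_i$ are read modulo $m$.

Let $G_0(z) = c_0z \in \Cb^d$, where $c_0>0$ is chosen so that $\norm{G_0}^2 \leq 1/2$ on $\Ob$. We will define maps $G_j$ into $E_j$, holomorphic near $\Ob$, and we write
\begin{align*}
F_j = G_0+\dots+G_j, \qquad \rho_j = 1-\norm{F_j}^2, \qquad \rho_{-1}=1.
\end{align*}
Suppose $F_{j-1}$ is defined. For $p \in P_j$ choose linear isometric embeddings $V_p : \Cb^{d+1} \to E_j$ so that
\begin{itemize}
\item the image of $V_p$ is orthogonal to $F_{j-1}(p)$,
\item the images of $V_p$ and $V_{p'}$ are orthogonal when $0<K(p,p') \leq 2R$.
\end{itemize}
The dimension of $E_j$ allows us to choose these one at a time. Then put
\begin{align*}
G_j := \sum_{p \in P_j} a_pV_pf_p, \qquad a_p := \begin{cases} (\beta\theta^{j-1})^{1/2} & \text{if } \rho_{j-1}(p) \geq \frac34\theta^{j-1}, \\ (\beta'\theta^{j-1})^{1/2} & \text{otherwise.}\end{cases}
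\end{align*}
By Proposition~\ref{prop:peak} and \eqref{eq:sum}, for all $j \geq 0$,
\begin{align}\label{eq:G}
\sup_{\Ob}\norm{G_j} \lesssim \theta^{j/2} \quad \text{and} \quad [G_j]_{t_j} \lesssim \theta^{j/2}.
\end{align}
So $F := \sum_{j \geq 0} G_j$ is continuous on $\Ob$ and holomorphic in $\Omega$.

\subsection{The distance to the sphere} Let $j \geq 1$, $t=t_j$, $p \in P_j$, and $z \in \Ob$. Apply Lemma~\ref{lem:scales} to $G_0,\dots,G_{j-1}$ and sum the geometric series. This gives
\begin{align*}
\norm{F_{j-1}(z)-F_{j-1}(p)} &\lesssim L^{-\epsilon}\theta^{j/2}e^{2AK(z^t,p)}, \\
\norm{d(F_{j-1})_z(v)} &\lesssim L^{-\epsilon}\theta^{j/2}e^{2AK(z^t,p)}k(z^t;v).
\end{align*}
By the first orthogonality condition,
\begin{align*}
X_j := \ip{G_j,F_{j-1}} = \sum_{p \in P_j} a_p\ip{V_pf_p, F_{j-1}-F_{j-1}(p)}.
\end{align*}
So Proposition~\ref{prop:peak}, \eqref{eq:sum}, and the product rule give
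\begin{align}\label{eq:cross}
\abs{X_j(z)} \lesssim L^{-\epsilon}\theta^je^{-K(z^t,P_j)} \quad \text{and} \quad [X_j]_t \lesssim L^{-\epsilon}\theta^j.
\end{align}
Since $\rho_{j-1}-\rho_j = \norm{G_j}^2+2\Real X_j$, it follows that
\begin{align}\label{eq:step}
\abs{\rho_{j-1}(z)-\rho_j(z)} \lesssim \theta^je^{-K(z^t,P_j)} \quad \text{and} \quad [\rho_{j-1}-\rho_j]_{t_j} \lesssim \theta^j.
\end{align}
The last estimate also holds for $j=0$. Applying Lemma~\ref{lem:scales} to these differences gives
\begin{align}\label{eq:osc}
\abs{\rho_{j-1}(z)-\rho_{j-1}(p)} \lesssim L^{-\epsilon}\theta^je^{2AK(z^t,p)}.
\end{align}

\begin{lemma}\label{lem:defect}
If $R$ is large and $L$ is large in terms of $R$, then $\theta^j/2 \leq \rho_j \leq \theta^j$ on $\partial\Omega$ for all $j \geq 0$.
\end{lemma}

\begin{proof}
The case $j=0$ holds by the choice of $G_0$. Let $j \geq 1$, $t=t_j$, $z \in \partial\Omega$, and $P' = \{p \in P_j : K(z^t,p) \leq R\}$. The maps $V_p$ with $p \in P'$ have orthogonal images. The other terms of $G_j(z)$ have total norm $\lesssim e^{-R}\theta^{j/2}$ by \eqref{eq:sum}. So by \eqref{eq:cross},
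\begin{align*}
\Big|\rho_{j-1}(z)-\rho_j(z)-\sum_{p \in P'}a_p^2\norm{f_p(z)}^2\Big| \leq C(e^{-R}+L^{-\epsilon})\theta^{j-1}.
\end{align*}
Take $R$ and $L$ so large that the right side is at most $\eta\theta^{j-1}$, where $\eta = (1-\theta)/4$. By \eqref{eq:osc} we may also assume that $\abs{\rho_{j-1}(z)-\rho_{j-1}(p)} \leq \theta^{j-1}/20$ for all $p \in P'$.

Write $\rho_{j-1}(z) = x\theta^{j-1}$ and $\rho_j(z) = x'\theta^{j-1}$. By induction $1/2 \leq x \leq 1$, and we must show that $\theta/2 \leq x' \leq \theta$. Note that $\theta \geq 79/80$.

If $x<4/5$, then $x' \leq 4/5+\eta \leq \theta$. If $x \geq 4/5$, then $a_p^2 = \beta\theta^{j-1}$ for all $p \in P'$. By maximality some $p \in P'$ has $K(z^t,p) \leq 1/2$, and then $\norm{f_p(z)} \geq 1/2$. So $x' \leq 1-\beta/4+\eta \leq \theta$.

If $x \geq 7/10$, then $x' \geq 7/10-\beta S-\eta \geq 1/2$. If $x<7/10$, then $a_p^2 = \beta'\theta^{j-1}$ for all $p \in P'$. So $x' \geq 1/2-\beta'S-\eta = \theta/2$.
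\end{proof}

\begin{lemma}\label{lem:radial}
Suppose in addition that $L$ is sufficiently large. If $z \in \Omega$ and $j \geq 0$ is the least index with $\delta(z)>t_{j+1}$, then $1-\norm{F(z)}^2 \asymp \theta^j$. In particular $F(\Omega) \subset \Bb^N$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:defect} and the maximum principle, $\rho_{j+1}(z) \geq \theta^{j+1}/2$. For $i \geq j+2$ we have $z^{t_i}=z$, and $K(z,P_i) \geq A^{-1}\log L-1$ by \eqref{eq:B}. So for large $L$, \eqref{eq:step} gives
\begin{align*}
1-\norm{F(z)}^2 \geq \theta^{j+1}/2 - CL^{-1/A}\theta^j \geq \theta^{j+1}/4.
\end{align*}

The upper bound is trivial if $j=0$. Otherwise there is $x \in \partial\Omega$ with $\norm{z-x} \leq t_j$. By \eqref{eq:lip} and \eqref{eq:step},
\begin{align*}
1-\norm{F(z)}^2 \leq \rho_j(x)+C\sum_{i \leq j}\theta^i\frac{t_j}{t_i}+C\sum_{i>j}\theta^i \lesssim \theta^j. \quad \qedhere
\end{align*}
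\end{proof}

\subsection{Separating points} Fix $z,w \in \Omega$ with $\delta(w) \leq \delta(z)$. Write $n_i = n_{t_i}(z,w)$ and $\widehat K = \min\{1,K(z,w)\}$. Let $j \geq 0$ be the largest integer so that
\begin{align}\label{eq:j}
\delta(z) \leq t_i \quad \text{and} \quad n_i<1 \qquad \text{for all } 1 \leq i \leq j.
\end{align}
Then either $n_{j+1}=1$ or $z^{t_{j+1}}=z$. In both cases $\widehat K \leq n_{j+1}$. So by Lemma~\ref{lem:translation},
\begin{align}\label{eq:CL}
\widehat K \leq C_Ln_j,
\end{align}
where $C_L$ depends only on $\Omega$ and $L$.

\begin{lemma}\label{lem:separate}
If $R$, $L$, and $m$ are sufficiently large, in this order and independently of $z$ and $w$, then $\norm{F(z)-F(w)} \gtrsim \theta^{j/2}n_j$.
\end{lemma}

\begin{proof}
If $j=0$, then $\norm{F(z)-F(w)} \geq c_0\norm{z-w} \gtrsim n_0$, because $\delta(z^{t_0}) \geq t_0$. So let $j \geq 1$. The component of $F$ in $E_j$ is the sum of the $G_i$ with $i \geq 1$ and $i \equiv j$ modulo $m$. We treat separately the term $i=j$, the earlier terms, and the later terms.

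Since $\delta(z^{t_j})=t_j$, there is $p \in P_j$ with $K(z^{t_j},p) \leq 1/2$. Project $G_j(z)-G_j(w)$ onto the image of $V_p$. This removes the terms of all other $p' \in P_j$ with $K(z^{t_j},p') \leq R$. By Proposition~\ref{prop:peak} and \eqref{eq:sum},
\begin{align*}
\norm{G_j(z)-G_j(w)} \geq (c-Ce^{-R})\theta^{j/2}n_j.
\end{align*}

For $1 \leq i<j$, Proposition~\ref{prop:contraction} gives $n_i \lesssim L^{-\epsilon(j-i)}n_j$. Since $n_i<1$, Proposition~\ref{prop:peak} gives
\begin{align*}
\sum_{1 \leq i<j}\norm{G_i(z)-G_i(w)} \lesssim \sum_{1 \leq i<j}\theta^{i/2}n_i \lesssim L^{-\epsilon}\theta^{j/2}n_j.
\end{align*}

Finally, \eqref{eq:G}, Observation~\ref{obs:schwarz}, and \eqref{eq:CL} give
\begin{align*}
\sum_{i \geq j+m}\norm{G_i(z)-G_i(w)} \lesssim \sum_{i \geq j+m}\theta^{i/2}\widehat K \lesssim C_L\theta^{m/2}\theta^{j/2}n_j.
\end{align*}
Therefore
\begin{align*}
\norm{F(z)-F(w)} \geq \big(c-Ce^{-R}-CL^{-\epsilon}-CC_L\theta^{m/2}\big)\theta^{j/2}n_j,
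\end{align*}
and the coefficient is at least $c/2$ for suitable $R$, $L$, and $m$.
\end{proof}

\subsection{The end of the proof}\label{subsec:end} Fix $R$, $L$, and $m$ so that the last three lemmas hold. Constants may now depend on them. Define $\alpha \in (0,1)$ by $\theta = L^{-\alpha}$, so that $\theta^j \asymp t_j^\alpha$. Lemma~\ref{lem:radial} says that
\begin{align*}
1-\norm{F}^2 \asymp \delta^\alpha.
\end{align*}
With $z,w,j$ as in \eqref{eq:j}, Lemma~\ref{lem:separate} and \eqref{eq:CL} say that
\begin{align}\label{eq:sep}
\norm{F(z)-F(w)} \gtrsim t_j^{\alpha/2}\widehat K.
\end{align}

For $x,y \in \Bb^N$ we have $2\Real(1-\ip{x,y}) = (1-\norm{x}^2)+(1-\norm{y}^2)+\norm{x-y}^2$. Hence
\begin{align*}
\cosh K_{\Bb^N}(x,y) &= \frac{\abs{1-\ip{x,y}}}{\sqrt{(1-\norm{x}^2)(1-\norm{y}^2)}} \\
&\geq 1+\frac{\norm{x-y}^2}{2\sqrt{(1-\norm{x}^2)(1-\norm{y}^2)}}.
\end{align*}
Put $Y = t_j^2/(\delta(z)\delta(w))$. Then $Y \gtrsim 1$ and
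\begin{align}\label{eq:cosh}
\cosh K_{\Bb^N}(F(z),F(w)) \geq 1+cY^{\alpha/2}\widehat K^2.
\end{align}

On the other hand, $K(z,w) \lesssim \log(2+Y)$. If $j=0$, this follows directly from \eqref{eq:upper}. If $j \geq 1$, then $w' = w+z^{t_j}-z$ lies in $B_\Omega(z^{t_j},1)$, and we apply \eqref{eq:upper} to the pairs $z,z^{t_j}$ and $w',w$.

If $K(z,w) \leq 1$, then \eqref{eq:cosh} gives $K_{\Bb^N}(F(z),F(w)) \gtrsim K(z,w)$. If $K(z,w)>1$, it gives
\begin{align*}
K_{\Bb^N}(F(z),F(w)) \gtrsim \log(2+Y) \gtrsim K(z,w).
\end{align*}
So $F$ is bi-Lipschitz for the distances. For $h \in \Hol(\Omega,\Delta)$ it follows that $\abs{h(z)-h(w)} \lesssim K_{\Bb^N}(F(z),F(w))$. Letting $w \to z$ and using \eqref{eq:A} gives
\begin{align*}
k(z;v) \leq A\gamma(z;v) \lesssim k_{\Bb^N}(F(z);dF_z(v)).
\end{align*}
This proves (2).

It remains to prove the H\"older estimates. By \eqref{eq:lip} and \eqref{eq:G},
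\begin{align*}
\norm{F(z)-F(w)} \lesssim \sum_{i \geq 0} t_i^{\alpha/2}\min\{1,\norm{z-w}/t_i\} \lesssim \norm{z-w}^{\alpha/2}.
\end{align*}
For the inverse, note that $\norm{z-w} \lesssim \widehat K$. Also $\norm{z-w} \lesssim t_j^\epsilon$, by \eqref{eq:euclid} if $j \geq 1$ and trivially if $j=0$. So \eqref{eq:sep} gives $\norm{F(z)-F(w)} \gtrsim \norm{z-w}^{1+\alpha/(2\epsilon)}$. Both estimates extend to $\Ob$ by continuity. \qed

\section{Proofs of the remaining results}

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
A bounded convex domain is $\Cb$-convex and has Lipschitz boundary. On a bounded $\Cb$-convex domain, $k \leq 4\gamma$ by~\cite[Proposition 1]{NPZ2011}.

For \eqref{eq:B} we repeat an argument from~\cite[Section 3]{Z2017}. Let $x \in \partial\Omega$ be closest to $z$. Some complex hyperplane through $x$ misses $\Omega$ by~\cite[Theorem 2.3.9]{APS2004}. Let $\ell$ be a complex affine function whose modulus is the distance to this hyperplane. Then $\abs{\ell(z)} \leq \delta(z)$ and $\abs{\ell(w)} \geq \delta(w)$. The domain $\ell(\Omega)$ omits $0$, and it is simply connected by~\cite[Theorem 2.3.6]{APS2004}. So the Koebe one-quarter theorem gives
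\begin{align*}
K(z,w) \geq K_{\ell(\Omega)}(\ell(z),\ell(w)) \geq \frac14\log\abs{\frac{\ell(w)}{\ell(z)}} \geq \frac14\log\frac{\delta(w)}{\delta(z)}.
\end{align*}

Thus \eqref{eq:A} and \eqref{eq:B} hold with $A=4$. If $(\Omega,K)$ is Gromov hyperbolic, then Theorem~\ref{thm:main} provides the embedding. Conversely, $(\Omega,K)$ is proper and geodesic, so it is Gromov hyperbolic if it embeds quasi-isometrically into $\Bb^N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite_type}]
In case (1), $(\Omega,K)$ is Gromov hyperbolic by~\cite{F2022}. Let $\varrho$ be a smooth defining function. By~\cite[Theorem 1]{C1989}, near $\partial\Omega$ the metrics $k(z;v)$ and $\gamma(z;v)$ are both comparable to one explicit expression, which is at least a constant multiple of $\abs{\partial\varrho_z(v)}/\abs{\varrho(z)}$. This gives \eqref{eq:A}, and integration along curves gives \eqref{eq:B}. So Theorem~\ref{thm:main} applies.

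In case (2), Gromov hyperbolicity is equivalent to finite type. This is~\cite[Theorem 1.1]{Z2016} for convex domains and~\cite[Theorem 1.1]{S2026} in general. So Theorem~\ref{thm:convex} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:consequences}]
Let $F$ be the map of Theorem~\ref{thm:main}, extended to $\Ob$. The Carath\'eodory and Kobayashi distances of $\Bb^N$ agree. So the Carath\'eodory distance from $z$ to $w$ in $\Omega$ lies between $K_{\Bb^N}(F(z),F(w))$ and $K(z,w)$, which proves (1). Since $F$ is injective on $\Ob$ and maps $\partial\Omega$ into the unit sphere, the function $(1+\ip{F,F(x)})/2$ peaks at $x \in \partial\Omega$. This proves (2).

For (3), restrict the complex hyperbolic metric to the closed submanifold $F(\Omega)$. The result is a complete K\"ahler metric. By the Gauss equation, its bisectional curvature on unit vectors $X,Y$ is that of the ball minus a fixed positive multiple of $\norm{\mathrm{II}(X,Y)}^2$, where $\mathrm{II}$ is the second fundamental form. So it suffices to bound $\mathrm{II}$.

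After an automorphism of $\Bb^N$ we may work at the point $0 \in F(\Omega)$. Since $F$ is bi-Lipschitz, for each unit tangent vector $X$ there is $\varphi \in \Hol(\Delta,F(\Omega))$ with $\varphi(0)=0$ and $\varphi'(0)=cX$, where $c>0$ is uniform. The Christoffel symbols of the ball vanish at $0$, so $c^2\mathrm{II}(X,X)$ is the normal component of $\varphi''(0)$. This has norm at most $2$ by the Cauchy estimates. Polarization completes the proof.
\end{proof}

\end{document}
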